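# Quenched linear response for chaotic fluid models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$-dimensional fluid models with an energy-conserving quadratic nonlinearity and additive, possibly degenerate, noise. They include the Lorenz 96 system and the Galerkin truncations of the Navier–Stokes equations in dimensions two and three. Given $r<N/2$, we show that under sufficiently strong forcing, where the dynamics is chaotic, the sample measures are $C^r$ in the parameters in mean square. Along one-parameter families they are almost surely $C^{r-1/2}$. The derivative is given by Ruelle's formula, which converges exponentially fast. No hyperbolicity is assumed. We also obtain quenched exponential mixing, and show that the regularity persists when white noise is replaced by coin tossing.

## 1. Introduction

A randomly forced system has two kinds of long-time statistics. The stationary measure describes averages over the noise. The sample measures $\mu_\omega$ describe an ensemble of initial conditions that have all undergone the same forcing $\omega$ since the remote past [LY88]. Chekroun, Simonnet and Ghil [CSG11] proposed the latter as a description of a time-dependent climate. One would like to know whether $\mu_\omega$ is differentiable in the parameters of the model when $\omega$ is fixed, and whether Ruelle's formula [Ru97] gives the derivative. This is the problem of *quenched linear response*.

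For the stationary measure, response theory applies to realistic models, because averaging over the noise is regularizing: see [HM10], and [GL26] for time-dependent systems. Once $\omega$ is fixed this effect disappears. Sedro and Rugh [SR21], who cite climate science as a motivation, gave the first quenched results, for uniformly expanding maps. Later work covers Anosov and partially hyperbolic cocycles [DS20, CN21, DH26], maps expanding on average [DGS22, DH24], and intermittent maps [DGTS24]. The systems treated in these papers are expanding, possibly non-uniformly, or preserve a cone field.

No such structure is known for the usual models of fluid and climate dynamics. Even the positivity of their top Lyapunov exponent is recent. It was proved for Lorenz 96 in [BBP22], for high truncations of the two-dimensional Navier–Stokes equations in [BP21], and for the untruncated equations with special forces in [LLLZ26]. Moreover, chaos does not imply linear response, as unimodal maps show [BBS15].

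We prove quenched linear and higher-order response for the equation
$$dX_t=b(X_t)\,dt+\Sigma\,dW_t,\qquad b(x)=R\,B(x)-Ax+f,\qquad x\in\mathbb R^N,\ N\ge3, \tag{1.1}$$
when $R$ is large. Here $B(x)=B(x,x)$ with $B$ symmetric and bilinear, $W$ is a two-sided Brownian motion in $\mathbb R^m$, and $\Sigma$ is a matrix with columns $\sigma_1,\dots,\sigma_m$. The process $RX_t$ has nonlinearity $B$, damping $A$ and force $R(f\,dt+\Sigma\,dW_t)$, so $R$ plays the role of a Grashof number.

Our approach has two ingredients. As in [SR21], the transfer operators act on a scale of spaces, and each derivative in the parameter costs one unit of the scale. We use weighted Sobolev spaces $H^{-s}$ and ask for contraction in mean square only. For volume-preserving random flows, such a contraction was found for the Kraichnan model in [CDG24], and by pseudodifferential methods for small $s$ in [BFP24, DD25]. Its stability is studied in [ACF26]. The link between mixing, negative moments of the derivative and the two-point motion goes back to [BS88, DKK04].

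Response requires contraction on a range of $s$ of length greater than one, and our flows are dissipative. The second ingredient, Theorem 3.1, shows that this range fills up $(0,N/2)$ as $R\to\infty$. At the midpoint $s=N/2$ the nonlinearity acts as a skew-symmetric operator on the cosphere bundle. This leads to a principal eigenvalue problem with large drift, in the spirit of [BHN05]. We solve it by a compactness argument using the shear between energy levels, a mechanism exploited for Lyapunov exponents in [BBP22].

The paper is organized as follows. Section 2 contains an abstract response theorem, and Section 3 the estimate of negative moments. In Section 4 we apply both to the transfer operators of (1.1) and treat the examples. Moment bounds are collected in Appendix A, and bracket and controllability properties in Appendix B.

We end this introduction with the hypotheses, two examples and the main results. We call $(B,A,f,\Sigma)$ *admissible* if the following hold.

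- **(A1)** (conservation and damping) $x\cdot B(x)=0$, $\operatorname{div}B=0$, and $x\cdot Ax>0$ for $x\ne0$.
- **(A2)** (irreducibility) The matrices $B(v,\cdot)$, $v\in\mathbb R^N$, have no common invariant subspace other than $0$ and $\mathbb R^N$.
- **(A3)** (saturation) Let $E_0$ be the range of $\Sigma$, and let $E_{n+1}$ be the largest subspace of the convex cone generated by $E_n\cup B(E_n)$. Then $E_n=\mathbb R^N$ for some $n$.

Condition (A2) says that no proper linear projection of $\dot x=B(x)$ satisfies a closed equation. Condition (A3) is the usual saturation condition [AS05], and is automatic for non-degenerate noise.

**Example 1.1 (Lorenz 96).** Let $N\ge4$, $A=\mathrm{Id}$ and $B(x)_i=(x_{i+1}-x_{i-2})x_{i-1}$ for $i\in\mathbb Z/N\mathbb Z$. The force $f$ is arbitrary, and the range of $\Sigma$ contains two consecutive basis vectors.

**Example 1.2 (Galerkin–Navier–Stokes).** Let $D\in\{2,3\}$ and $K\ge2$. The phase space consists of the real divergence-free vector fields on $\mathbb R^D/2\pi\mathbb Z^D$ with Fourier support in
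$$\mathcal Z=\{k\in\mathbb Z^D:0<|k|_\infty\le K\}.$$
If $\Pi$ is the $L^2$ projection onto this space, we take $B(v)=-\Pi(v\cdot\nabla v)$ and $A=-\nu\Delta$ with $\nu>0$. The force $f$ is arbitrary, and the range of $\Sigma$ contains the modes with $|k|^2\le2$.

Throughout, $U\subset\mathbb R^d$ is a closed ball, and $(B,A,f,\Sigma)$ is a smooth family of admissible data indexed by $u\in U$. We write $\Phi^{s,t}=\Phi^{s,t}_{\omega,u}$ for the flow from time $s$ to time $t$, and $\Phi^t=\Phi^{0,t}$. The time shift of the noise is $\tau^t$. Let $\mathcal O$ be the space of smooth functions that grow at most polynomially, together with each of their derivatives.

**Theorem 1.3.** *The two examples are admissible. For any smooth admissible family and any $1<r<N/2$, there is $R_0$ such that the following holds for $R\ge R_0$. Let $\rho\in C_c^\infty$ be a probability density. For each $u$, the limit*
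$$\mu_{\omega,u}=\lim_{n\to\infty}(\Phi^{-n,0}_{\omega,u})_*\rho \tag{1.2}$$
*exists almost surely and does not depend on $\rho$. It is the sample measure of the unique stationary measure. Moreover:*

1. *For $\varphi\in\mathcal O$, the map $u\mapsto\mu_{\cdot,u}(\varphi)\in L^2(\Omega)$ is $C^r$.*
2. *Suppose $r>d/2$. For almost every $\omega$, the limit (1.2) exists for all $u\in U$, and $u\mapsto\mu_{\omega,u}(\varphi)$ is $C^{r-d/2}$ for all $\varphi\in\mathcal O$.*
3. *If $d=1$ and $\Sigma$ does not depend on $u$, then for each $u$ and $\varphi\in\mathcal O$, almost surely,*
$$\partial_u\mu_{\omega,u}(\varphi)=\int_0^\infty\Big(\int \partial_ub\cdot\nabla\big(\varphi\circ\Phi^{-t,0}_{\omega,u}\big)\,d\mu_{\tau^{-t}\omega,u}\Big)\,dt. \tag{1.3}$$
*The inner integral has $L^2(\Omega)$ norm at most $Ce^{-ct}$, with $c>0$.*
4. *For each $u$, almost surely, $\mu_{\omega,u}$ gives no mass to sets of Hausdorff dimension less than $2r$. For $\varphi,\psi\in\mathcal O$ with $\psi$ bounded,*
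$$\Big\|\int\psi\cdot\varphi\circ\Phi^n\,d\mu_{\omega,u}-\mu_{\omega,u}(\psi)\,\mu_{\tau^n\omega,u}(\varphi)\Big\|_{L^2(\Omega)}\le Ce^{-cn}.$$

For one-parameter families, the response is therefore almost surely $C^1$ at large $R$ as soon as $N\ge4$. For Lorenz 96 with the customary $N=40$, it is almost surely $C^{19}$.

The regularity does not require Gaussian noise. For $h=1/n$, let $W^h$ be the step function with jumps $\sqrt h\,\zeta_k$ at the times $kh$, where the $\zeta_k$ are independent and uniform in $\{\pm1\}^m$. We set $W^0=W$.

**Theorem 1.4.** *For each $R\ge R_0$ there is $h_0>0$ such that, if $W$ is replaced by $W^h$ with $h\le h_0$, the limit (1.2) exists and items 1, 2 and 4 remain true.*

In this case one composes finitely many diffeomorphisms at random, and the Markov operator itself has no smoothing property.

**Remark 1.5.** For large $R$ the top Lyapunov exponent of (1.1) is positive and the sample measures are singular (Remarks 3.5 and 4.4). Thus $D\Phi^{-t,0}$ grows exponentially, and (1.3) converges by cancellation. The threshold $R_0$ comes from a compactness argument and depends on the model, in particular on $N$. We obtain nothing for the untruncated equations, and we do not claim that the order $N/2$ is optimal.

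## 2. Cocycles contracting in mean square, with loss of regularity

Let $(H_s)_{s>0}$ be an increasing family of separable Hilbert spaces. We assume that the norms decrease with $s$ and satisfy
$$\|g\|_{s+\gamma}\le\|g\|_s^{1-\gamma}\|g\|_{s+1}^\gamma,\qquad 0\le\gamma\le1.$$
Let $\mathcal D$ be a subspace that is dense in each $H_s$, and $\ell$ a linear form that is continuous on each $H_s$. We write $H_s^0=H_s\cap\ker\ell$. For a random vector $g$ we set $[g]_s=(\mathbb E\|g\|_s^2)^{1/2}$.

Let $L_1,L_2,\dots$ be independent, identically distributed random families $L_j=(L_j(u))_{u\in U}$ of linear maps of $\mathcal D$ preserving $\ell$. We assume that they have derivatives $\partial_u^\beta L_j:\mathcal D\to\mathcal D$. We also assume that, for $g\in\mathcal D$, the product $L_1\cdots L_ng$ is smooth in $u$ with values in each $H_s$ and obeys the Leibniz rule.

Fix $\delta>0$ and $r=k+\gamma$, with $k\in\mathbb N$ and $0<\gamma<1$. We make two assumptions, with constants independent of $u$.

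- **(H1)** (loss of regularity) For all $s$ and $\beta$, $[\partial_u^\beta L_1g]_{s+|\beta|}\le C_{s,\beta}\|g\|_s$.
- **(H2)** (contraction) For $s\in\{\delta+i,\ \delta+i+\gamma:\ i=0,\dots,k\}$ and $g\in H^0_s$, $[L_1\cdots L_ng]_s\le Ce^{-cn}\|g\|_s$.

By conditioning, these bounds extend to random $g$ independent of the operators involved, with $[g]_s$ on the right.

**Theorem 2.1.** *Let $\rho\in\mathcal D$ with $\ell(\rho)=1$. Then $L_1\cdots L_n\rho$ converges, almost surely and in $L^2(\Omega;H_\delta)$, to a limit $\mu_u$ independent of $\rho$. Moreover:*

1. *The map $u\mapsto\mu_u\in L^2(\Omega;H_{\delta+r})$ is $C^r$.*
2. *If $0<r'<r-d/2$, the convergence holds almost surely in $C^{r'}(U;H_{\delta+r})$.*
3. *If $r>1$ and $\mu_u^{(j)}=\lim_nL_{j+1}\cdots L_n\rho$, then, in $L^2(\Omega;H_{\delta+1})$,*
$$\partial_u\mu_u=\sum_{j\ge1}L_1\cdots L_{j-1}(\partial_uL_j)\,\mu_u^{(j)}. \tag{2.1}$$

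**Proof:** Set $\Delta_n=L_1\cdots L_n(L_{n+1}-1)\rho$. For $|\beta|\le k$, the derivative $\partial_u^\beta\Delta_n$ is a sum of at most $(n+1)^k$ products, each with at most $k$ differentiated factors.

We read such a product from right to left. After the first factor, all vectors lie in $\ker\ell$. We apply (H1) to the first factor and to the differentiated ones. The other factors form at most $k+1$ blocks, of total length at least $n-k$, to which we apply (H2). After decreasing $c$, this gives
$$[\partial_u^\beta\Delta_n]_{\delta+|\beta|}\le Ce^{-cn}. \tag{2.2}$$
The case $\beta=0$ proves convergence, and (H2) shows that the limit does not depend on $\rho$.

By (H1), the mean value inequality and interpolation,
$$[(\partial_u^\beta L_1(u)-\partial_u^\beta L_1(u'))g]_{s+|\beta|+\gamma}\le C|u-u'|^\gamma\|g\|_s.$$
We now change $u$ into $u'$ one factor at a time. Each resulting product has at most one additional special factor, and the parameter is constant on each block. Hence, for $|\beta|=k$,
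$$[\partial_u^\beta\Delta_n(u)-\partial_u^\beta\Delta_n(u')]_{\delta+r}\le Ce^{-cn}|u-u'|^\gamma. \tag{2.3}$$
Thus $\sum_n\Delta_n$ converges in $C^r(U;L^2(\Omega;H_{\delta+r}))$, which proves item 1.

Let $0<\gamma'<\gamma$. Integrating the square of (2.3) against $|u-u'|^{-d-2\gamma'}du\,du'$ and using (2.2), we get
$$\mathbb E\|\Delta_n\|^2_{W^{k+\gamma',2}(U;H_{\delta+r})}\le Ce^{-2cn}.$$
These norms are therefore almost surely summable. Item 2 follows from the Sobolev embedding, with $\gamma'$ close to $\gamma$.

Finally, the $j$-th term in the Leibniz expansion of $\partial_u(L_1\cdots L_n\rho)$ has $[\,\cdot\,]_{\delta+1}$ norm at most $Ce^{-cj}$, uniformly in $n$. It converges to the $j$-th term of (2.1), which gives item 3. $\square$

## 3. Negative moments of the cotangent cocycle

In this section the noise is Brownian. By (A1) we may fix $a\in(0,\frac12]$, $C_0$ and $\eta>0$, independent of $R$ and $u$, such that
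$$2x\cdot b(x)\le-4a|x|^2+C_0,\qquad16\eta\|\Sigma\|^2\le a. \tag{3.1}$$
Let $V(x)=e^{\eta|x|^2}$, and let $M=\mathbb R^N\times S^{N-1}$ carry the product volume. For $(x,\xi)\in M$, put $X_t=\Phi^t(x)$ and $\xi_t=D\Phi^t(x)^{-T}\xi$. For $0\le p\le N$, define
$$Q_t\psi(x,\xi)=\mathbb E\big[|\xi_t|^{-p}\psi(X_t,\xi_t/|\xi_t|)\big],\qquad\kappa_t(p)=\sup_M\frac{Q_tV}{V}.$$
Since $|\xi_t|^{-1}\le\|D\Phi^t(x)\|$, Lemma A.1 gives, for bounded $t$,
$$Q_tV\le C\exp(\eta e^{-at}|x|^2). \tag{3.2}$$
The function $\kappa_t(p)$ is submultiplicative in $t$, so the moment Lyapunov exponent
$$\Lambda(p)=\lim_{t\to\infty}t^{-1}\log\kappa_t(p)\in[-\infty,\infty)$$
exists. It is convex in $p$ by Hölder's inequality, and $\Lambda(0)\le0$ by (A.2).

**Theorem 3.1.** *As $R\to\infty$, $\Lambda(p)\to-\infty$, uniformly for $u\in U$ and for $p$ in compact subsets of $(0,N)$.*

The proof has three steps. We first construct an eigenfunction. We then prove an energy estimate at $p=N/2$ that is uniform in $R$. Finally we show that the squared eigenfunctions can have no limit.

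### 3.1. An eigenfunction

A vector field $Y$ on $\mathbb R^N$ lifts to a field $\widehat Y$ on $M$, whose vertical part is the projection of $-DY(x)^T\xi$ onto the sphere. Lifting preserves brackets. Writing $\partial_j=\sigma_j\cdot\nabla_x$, the generator of $Q_t$ is
$$\mathcal G=\widehat b+p\,\xi\cdot Db(x)\xi+\tfrac12\sum_j\partial_j^2.$$
It satisfies Hörmander's condition by Lemma B.2.

**Lemma 3.2.** *If $\Lambda=\Lambda(p)>-\infty$, there is a smooth $\psi\not\equiv0$ with $0\le\psi\le V$, $Q_t\psi=e^{\Lambda t}\psi$ and $\mathcal G\psi=\Lambda\psi$. In addition, $\Lambda(N)\le0$.*

**Proof:** For $z>\Lambda$, let $\mathcal R_z=\int_0^\infty e^{-zt}Q_t\,dt$ and $m_z=\sup\mathcal R_zV/V$. Put $z'=z-1/(2m_z)$. Positivity and the expansion $\mathcal R_{z'}=\sum_n(z-z')^n\mathcal R_z^{n+1}$ give $\mathcal R_{z'}V\le2m_zV$. By (3.2), $Q_tV\le CQ_{t'}V$ for $t-1\le t'\le t$, so $Q_tV\le C'e^{z't}V$. Hence $\Lambda\le z'$, and $m_z\to\infty$ as $z\downarrow\Lambda$.

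By Lemma A.1 we may differentiate under the expectation, so $Q_tV$ is smooth and solves the backward Kolmogorov equation. Therefore $\psi_z=\mathcal R_zV/m_z$ is continuous and satisfies $(z-\mathcal G)\psi_z=V/m_z$ in the sense of distributions. We also have $\sup\psi_z/V=1$ and
$$\psi_z=e^{-zt}Q_t\psi_z+m_z^{-1}\int_0^te^{-zt'}Q_{t'}V\,dt'. \tag{3.3}$$
The local subelliptic estimates [Hö85, §22.2] bound $\psi_z$ in $C^\infty_{\rm loc}$. Let $\psi$ be a limit point as $z\downarrow\Lambda$. By (3.2) and (3.3) with $t=1$, we have $\psi_z\le V/2$ outside a fixed compact set when $z$ is close to $\Lambda$. So $\psi\not\equiv0$. Passing to the limit gives both eigenvalue equations.

For the last claim we may assume $\Lambda(N)>-\infty$. For an invertible matrix $G$,
$$\int_{S^{N-1}}|G\xi|^{-N}F(G\xi/|G\xi|)\,d\xi=|\det G|^{-1}\int_{S^{N-1}}F\,d\xi.$$
Since $\det D\Phi^t=e^{-t\operatorname{tr}A}\le1$, the function $\bar\psi(x)=\int\psi(x,\xi)\,d\xi$ satisfies
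$$e^{\Lambda(N)t}\bar\psi(x)\le\mathbb E\bar\psi(X_t)\le CV(x)$$
for all $t$, by (A.2). Hence $\Lambda(N)\le0$. $\square$

### 3.2. The energy estimate

**Lemma 3.3.** *Suppose that $R_n\to\infty$, $u_n\to u$, and the corresponding exponents $\Lambda(N/2)$ are bounded below. Then there is a probability measure $\lambda$ on $M$ with the following properties, where $B$ and $\sigma_j$ are taken at $u$. It is invariant under the flow of $\widehat B$, and*
$$\|(e^{t\widehat\sigma_j})_*\lambda-\lambda\|_{TV}\le C|t|\qquad(t\in\mathbb R,\ 1\le j\le m). \tag{3.4}$$

**Proof:** The projection onto the sphere of a linear field $G\xi$ has divergence $\operatorname{tr}G-N\xi\cdot G\xi$. It follows that $\operatorname{div}\widehat b=N\xi\cdot Db\,\xi$. For $p=N/2$ we thus have
$$\mathcal G=\big(\widehat b+\tfrac12\operatorname{div}\widehat b\big)+\tfrac12\sum_j\partial_j^2,$$
and the operator in parentheses is skew-symmetric.

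Let $\psi$ be given by Lemma 3.2, and let $g$ be the multiple of $V^{-2}\psi$ with $\int g^2=1$. Note that $g=O(V^{-1})$ for each fixed $R$. We multiply $\mathcal G(V^2g)=\Lambda V^2g$ by $\chi V^{-2}g$, with $\chi\in C_c^\infty(M)$, and integrate by parts. With $l_j=4\eta\,\sigma_j\cdot x$, this gives
$$\frac12\sum_j\int\chi(\partial_jg)^2+\int\chi(\Lambda+q)g^2=\int\Big(-\frac12\widehat b\chi+\frac14\sum_j\partial_j^2\chi-\frac12\sum_jl_j\partial_j\chi\Big)g^2, \tag{3.5}$$
where
$$q=-4\eta\,x\cdot b(x)-\tfrac12\sum_jl_j^2.$$
By (A1), $q$ does not depend on $R$. By (3.1), $q\ge\eta a|x|^2-C$.

First let $\chi$ be a cutoff to the ball $|x|\le K$, and let $K\to\infty$. The right side of (3.5) tends to zero by the decay of $g$. We obtain
$$\frac12\sum_j\int(\partial_jg)^2+\eta a\int|x|^2g^2+\Lambda\le C,$$
with $C$ independent of $R$ and $u$. Along our sequence, $\Lambda$ is therefore bounded, the probability measures $g^2\,dx\,d\xi$ are tight, and $\|\partial_j(g^2)\|_{L^1}\le2\|\partial_jg\|_{L^2}\le C$. Let $\lambda$ be a weak limit point. Lower semicontinuity of the total variation gives (3.4).

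Now fix $\chi$ and divide (3.5) by $R_n$. Only the contribution of $R_nB$ to $\widehat b\chi$ survives in the limit, so $\int\widehat B\chi\,d\lambda=0$. As $\widehat B$ is complete, $\lambda$ is invariant under its flow. $\square$

### 3.3. Shear

**Lemma 3.4.** *No probability measure has the properties in Lemma 3.3.*

**Proof:** Suppose that $\lambda$ has them. Let $x_t=e^{tB}x$ and $\xi_t=(De^{tB}(x))^{-T}\xi$. The quantities $|x_t|$ and $\xi_t\cdot B(x_t)$ are conserved. Differentiating the identity $e^{tB}(cx)=c\,e^{ctB}x$ at $c=1$ and pairing with $\xi_t$, we get
$$\xi\cdot x=\xi_t\cdot x_t+t\,\xi\cdot B(x).$$
Thus $|\xi_t|\to\infty$ whenever $\xi\cdot B(x)\neq0$. It follows that the function $\xi\cdot B(x)$ on $M$ tends to zero along every orbit of $\widehat B$. By invariance, $\lambda$ is carried by
$$Z=\{(x,\xi)\in M:\xi\cdot B(x)=0\}.$$
This set has zero volume, since $B\ne0$.

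Let $n=\dim M$. For a word $\mathbf y=(Y_1,\dots,Y_n)$ in the fields $\widehat B,\widehat\sigma_1,\dots,\widehat\sigma_m$ and for $t\in\mathbb R^n$, put $F_t=e^{t_nY_n}\circ\dots\circ e^{t_1Y_1}$. Let $M_{\mathbf y}$ be the open set of points $z$ such that $t\mapsto F_t(z)$ has rank $n$ somewhere. The fields are bracket generating by Lemma B.2. So the finitely many sets $M_{\mathbf y}$ cover $M$, by the standard construction in the proof of the accessibility theorem [Ju97, Ch. 3].

For $z\in M_{\mathbf y}$, the map $t\mapsto F_t(z)$ is real analytic, so it has rank $n$ almost everywhere. Hence $F_t(z)\notin Z$ for almost every $t$. By Fubini's theorem, $\lambda(M_{\mathbf y}\cap F_t^{-1}Z)=0$ for almost every $t$.

On the other hand, invariance and (3.4) give $\lambda(F_t^{-1}Z)\ge1-C|t|$. Letting $t\to0$, we find $\lambda(M_{\mathbf y})=0$ for every word. This is impossible. $\square$

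**Proof of Theorem 3.1:** By Lemmas 3.3 and 3.4 and the compactness of $U$, $\Lambda(N/2)\to-\infty$ uniformly in $u$. The theorem follows by convexity, since $\Lambda(0)\le0$ and $\Lambda(N)\le0$. $\square$

**Remark 3.5.** We have $|\xi_t|\le e^{t\operatorname{tr}A}\|D\Phi^t\|^{N-1}$. By Jensen's inequality, Theorem 3.1 implies that the top Lyapunov exponent tends to $+\infty$ with $R$. This is the conclusion of [BBP22, BP21] for the models considered there.

## 4. Dynamical applications

### 4.1. A scale of spaces for the transfer operators

Let $w=V^{1/2}$. We take $H_s$ to be the space of distributions $g$ with
$$\|g\|_s=\|wg\|_{H^{-s}(\mathbb R^N)}<\infty,$$
and we set $\mathcal D=C_c^\infty$ and $\ell(g)=\langle g,1\rangle$. Let $\chi_K=\chi(\cdot/K)$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball. Each $\varphi\in\mathcal O$ defines a continuous linear form on $H_s$, and $\chi_K\varphi\to\varphi$ in the dual norm. In particular, a limit in $H_s$ of probability measures is a probability measure.

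For a positive measure $\mu$ and $0<s<N/2$, positivity of the Bessel kernel and its behaviour at the origin give
$$\iint_{|x-y|\le1}|x-y|^{2s-N}\,d\mu(x)\,d\mu(y)\le C\|\mu\|_s^2. \tag{4.1}$$

The transfer operator is $\mathcal L^tg=(\Phi^t)_*g$. From now on constants may depend on $R$. When $h>0$, times are integers.

**Lemma 4.1.** *Let $s>0$, $q\in\mathcal O$, and let $\beta$ be a multi-index. The norm of $q\,\partial_u^\beta\mathcal L^t:H_s\to H_{s+|\beta|}$ is bounded in $L^4(\Omega)$. The norm of $\mathcal L^t(1-\chi_K):H_s\to H_s$ tends to zero in $L^4(\Omega)$ as $K\to\infty$. Both statements are uniform in $u$, in $h$, and for $t$ in compact subsets of $(0,\infty)$.*

**Proof:** After conjugation by $w$, the transpose of the first operator is
$$v\mapsto w^{-1}\partial_u^\beta\big[(qwv)\circ\Phi^t\big].$$
Its $x$-derivatives of order at most $k$ are finite sums of terms $e(x)\,(\partial^\alpha v)\circ\Phi^t$, with $|\alpha|\le k+|\beta|$. Each derivative of a coefficient $e$ is bounded by $(w\circ\Phi^t)/w$ times a polynomial in $|x|$, $|\Phi^t(x)|$ and the derivatives of $\Phi^t$. Lemma A.1, with $\theta$ slightly larger than $2\eta$, gives
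$$\mathbb E|\partial^{\alpha'}e(x)|^4\le Ce^{-c|x|^2}\quad\text{for every }\alpha'.$$
By the Sobolev embedding, $\sup|e|$ is bounded in $L^4(\Omega)$, and $\sup_{|x|\ge K}|e|\to0$ in $L^4(\Omega)$. Since $\Phi^t$ has constant Jacobian, this proves both claims for integer $s=k\geq 0$. The general case follows by interpolation. $\square$

Let $G^t=\mathbb E[(\mathcal L^t)^*\mathcal L^t]$, the adjoint being taken in $H_s$. Its quadratic form is $[\mathcal L^tg]_s^2$.

**Lemma 4.2.** *Let $t\ge1$ be an integer. For $h=0$, the essential norm of $G^t$ is $e^{t\operatorname{tr}A}\kappa_t(2s)$. Moreover, $(u,h)\mapsto G^t$ is norm continuous at each point $(u,0)$.*

**Proof:** We identify $H_s$ with $L^2$ through $g\mapsto(1-\Delta)^{-s/2}(wg)$. Let $\mathfrak A$ be the norm closure of the sums of a compact operator and a classical pseudodifferential operator of order zero with compactly supported kernel. The principal symbol extends to a bounded linear map $\mathfrak A\to C_0(M)$. The essential norm of an element of $\mathfrak A$ is the supremum norm of its symbol [KoNi65].

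For a fixed noise path, let $G_K=(\mathcal L^t\chi_K)^*\mathcal L^t\chi_K$. Apart from cutoffs, weights and powers of $1-\Delta$, this is the conjugate of $(1-\Delta)^{-s}$ by $\Phi^t$. By the change of variables formula [Hö85, Thm. 18.1.17], $G_K\in\mathfrak A$, with symbol
$$\chi_K(x)^2\,e^{t\operatorname{tr}A}\,\frac{V(\Phi^t(x))}{V(x)}\,|D\Phi^t(x)^{-T}\xi|^{-2s}.$$
The full symbol in that formula depends continuously on the diffeomorphism in the $C^\infty_{\rm loc}$ topology. So $G_K$ is a norm continuous function of $u$ and of the path, for the uniform topology on paths.

By Lemma 4.1, $\|G_K\|$ is bounded in $L^2(\Omega)$, and $\mathbb EG_K\to G^t$ in norm, uniformly in $(u,h)$. Hence $G^t\in\mathfrak A$. For $h=0$ its symbol is $e^{t\operatorname{tr}A}Q_tV/V$, with $p=2s$. This proves the first claim.

By the theorems of Donsker and Skorokhod, we may couple the paths so that $W^h\to W$ uniformly on $[0,t]$, almost surely. By uniform integrability, $\mathbb EG_K$ is norm continuous at $(u,0)$. The same then holds for its uniform limit $G^t$. $\square$

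### 4.2. Contraction in mean square

**Proposition 4.3.** *Let $0<s<N/2$, and suppose that $\Lambda(2s)+\operatorname{tr}A<0$ for every $u\in U$. There are $C,c,h_0>0$ such that*
$$[\mathcal L^ng]_s\le Ce^{-cn}\|g\|_s\qquad(g\in H_s^0,\ u\in U,\ h\le h_0).$$

**Proof:** First fix $u$ and take $h=0$. Choose an integer $T$ such that $G^T$ has essential norm at most $1/8$. By the spectral theorem and the density of $C_c^\infty$ in the dual of $H_s$, there are finitely many $\varphi_i\in C_c^\infty$ such that
$$[\mathcal L^Tg]_s^2\le\tfrac14\|g\|_s^2+\sum_i|\langle g,\varphi_i\rangle|^2\qquad(g\in H_s). \tag{4.2}$$
By independence of the increments of $W$,
$$[\mathcal L^{(n+1)T}g]_s^2\le\tfrac14[\mathcal L^{nT}g]_s^2+\sum_i\mathbb E|\langle\mathcal L^{nT}g,\varphi_i\rangle|^2. \tag{4.3}$$

*Step 1: decay for smooth data.* Let $\rho\in\mathcal D$ be a probability density. For $g=\rho$ the last sum in (4.3) is bounded, so $[\mathcal L^{nT}\rho]_s$ is bounded. Consider the two-point chain $(\Phi^{nT}x,\Phi^{nT}y)$ on $M_2=\{(x,y):x\ne y\}$, started from $\rho\otimes\rho$. By (4.1) and (A.2), its laws are tight in $M_2$. The chain is Feller, so it has an invariant probability measure $\pi_2$ on $M_2$.

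By Lemma B.3 the chain is strong Feller and irreducible, so its two-step transition probabilities are mutually equivalent. Doob's theorem [KS15] shows that its law converges to $\pi_2$ from every starting point. For $g\in\mathcal D\cap H_s^0$ it follows that
$$\mathbb E|\langle\mathcal L^{nT}g,\varphi_i\rangle|^2=\iint g(x)g(y)\,\mathbb E\big[\varphi_i(\Phi^{nT}x)\varphi_i(\Phi^{nT}y)\big]dx\,dy\longrightarrow\ell(g)^2\,\pi_2(\varphi_i\otimes\varphi_i)=0.$$
Then (4.3) gives $[\mathcal L^{nT}g]_s\to0$.

*Step 2: uniformity in $g$.* Represent the forms $\langle\cdot,\varphi_i\rangle$ on $H_s^0$ by vectors, and approximate these vectors by elements of the dense subspace $\mathcal D\cap H_s^0$. Let $F$ be the span of the approximations. If they are close enough, (4.2) gives $[\mathcal L^Tg]_s^2\le\frac12\|g\|_s^2$ for all $g\in H_s^0$ orthogonal to $F$.

Let $\alpha_n$ and $\beta_n$ be the suprema of $[\mathcal L^{nT}g]_s$ over the unit balls of $H_s^0$ and $F$ respectively. Since $F$ is finite-dimensional, Step 1 gives $\beta_n\to0$. Splitting $g$ along $F\oplus F^\perp$ and using independence, we get
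$$\alpha_{n+1}\le\beta_{n+1}+2^{-1/2}\alpha_n.$$
Hence $\alpha_n\to0$.

*Step 3: uniformity in $u$ and $h$.* Choose $n$ with $\alpha_n<1/2$. By Lemma 4.2 this inequality persists on a neighbourhood of $(u,0)$. Iterating it, and using Lemma 4.1 for the remaining time, gives exponential decay on that neighbourhood. We conclude by the compactness of $U$. $\square$

### 4.3. Sample measures and quenched linear response

We now prove Theorems 1.3 and 1.4, leaving the examples to §4.4. Choose a non-integer $r_1\in(r,N/2)$ and put $\delta=(N/2-r_1)/2$. By Theorem 3.1 there is $R_0$ such that
$$\Lambda(2s)+\operatorname{tr}A<0\qquad(R\ge R_0,\ u\in U,\ \delta\le s\le\delta+r_1).$$
Let $L_j=(\Phi^{-j,-j+1})_*$. Lemma 4.1 gives (H1). Proposition 4.3, applied to finitely many values of $s$, gives (H2) for $h\le h_0$. Theorem 2.1, with $r_1$ in place of $r$, yields the limit (1.2) and items 1 and 2.

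From now on we fix $u$ and drop it from the notation. The measure $\mu_\omega$ depends only on the past, and $\mathcal L^1\mu_\omega=\mu_{\tau\omega}$. Together with Lemma 4.1, this relation gives
$$[q\mu]_\delta<\infty\qquad(q\in\mathcal O). \tag{4.4}$$

*Identification of the limit.* Let $h=0$. The time-one chain of (1.1) is strong Feller and irreducible. By (A.2) it has a unique stationary measure $\pi$, which satisfies $\pi(V)<\infty$ and is stationary in continuous time. Since $\mathbb E\mu$ is stationary for this chain, $\mathbb E\mu=\pi$. The conditional expectation of $\mu$ given the noise on $[-t,0]$ is therefore $(\Phi^{-t,0})_*\pi$. By martingale convergence, $\mu=\lim_t(\Phi^{-t,0})_*\pi$. This is the definition of the sample measure, and it implies equivariance at all real times.

*Proof of item 4.* By (4.1), $\mu_\omega$ almost surely has finite energy of order $N-2\delta>2r$, which gives the dimension bound. The distribution $g=(\psi-\mu_\omega(\psi))\mu_\omega$ lies in $H_\delta^0$ and is independent of the future. By (4.4), $[g]_\delta<\infty$. The correlation in item 4 equals $\langle\mathcal L^ng,\varphi\rangle$, and Proposition 4.3 applies.

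*Proof of item 3.* Put $Y=\partial_ub$, and let $\Gamma_t(\varphi)$ be the inner integral in (1.3). By Jensen's inequality and independence,
$$\mathbb E|\Gamma_t(\varphi)|^2\le\int|Y|^2\,\mathbb E|\nabla(\varphi\circ\Phi^t)|^2\,d\pi. \tag{4.5}$$
By Lemma A.1 the right side is bounded for bounded $t$.

Suppose first that $\varphi\in C_c^\infty$. Then $\Gamma_t(\varphi)=\langle(\Phi^{-t,0})_*g_t,\varphi\rangle$, where $g_t=-\operatorname{div}(Y\mu_{\tau^{-t}\omega})$. This distribution has zero mass and is independent of $\Phi^{-t,0}$. By (4.4), $[g_t]_{\delta+1}\le C$. Proposition 4.3 and Lemma 4.1 give
$$\|\Gamma_t(\varphi)\|_{L^2(\Omega)}\le Ce^{-ct}\|\varphi/w\|_{H^{\delta+1}}\qquad(t\ge1). \tag{4.6}$$
Variation of constants gives
$$\partial_u\Phi^{t_0,t_1}=\int_{t_0}^{t_1}(D\Phi^{t,t_1}\,Y)\circ\Phi^{t_0,t}\,dt.$$
By equivariance, the $j$-th term of (2.1), tested against $\varphi$, therefore equals $\int_{j-1}^j\Gamma_t(\varphi)\,dt$. Summing over $j$ proves (1.3).

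For general $\varphi\in\mathcal O$, we apply this to $\chi_K\varphi$ and let $K\to\infty$. The bounds (4.5) and (4.6) justify the passage to the limit. $\square$

**Remark 4.4.** Along orbits, the density of the absolutely continuous part of $\mu_\omega$ is multiplied by $e^{\operatorname{tr}A}>1$ in each unit of time. By Poincaré recurrence this density vanishes, so $\mu_\omega$ is singular.

### 4.4. Proof of admissibility for Examples 1.1 and 1.2

Condition (A1) is classical in both cases. For (A3) we use the following observation. If $v,v'\in E_n$ and $B(v)=B(v')=0$, then $B(v\pm v')=\pm2B(v,v')$, so $B(v,v')\in E_{n+1}$.

**Lorenz 96.** Let $(e_j)$ be the standard basis and $S_j=2B(e_j,\cdot)$. Then $B(e_j)=0$ and
$$S_jx=x_{j-2}\,e_{j-1}+(x_{j+2}-x_{j-1})\,e_{j+1}-x_{j+1}\,e_{j+2}.$$
In particular $S_je_{j+1}=-e_{j+2}$, which proves (A3). It also shows that an invariant subspace $I$ containing one basis vector contains them all. Let $0\ne x\in I$.

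For $N\ge5$,
$$S_j^2x=-(x_{j+1}+x_{j-2})\,e_{j+1}-(x_{j+2}-x_{j-1})\,e_{j+2}.$$
If this vanished for all $j$, we would have $x_{i+3}=x_i=-x_i$ for all $i$. So $I$ meets some plane $\operatorname{span}(e_{j+1},e_{j+2})$ nontrivially. As $S_j$ acts on this plane by a quarter turn, $I$ contains the plane.

For $N=4$, a direct computation shows that $1-S_j-S_j^3$ is the coordinate projection onto $e_j$. In both cases $I$ contains a basis vector, and (A2) follows.

**Galerkin–Navier–Stokes.** The complexified phase space is $\bigoplus_{k\in\mathcal Z}F_k$, where $F_k=\{v\,e^{ik\cdot y}:v\in\mathbb C^D,\ v\cdot k=0\}$. If $j$, $k$ and $l=j+k$ belong to $\mathcal Z$, then
$$2B(ve^{ij\cdot y},v'e^{ik\cdot y})=-i\,P_l\big[(v\cdot k)v'+(v'\cdot j)v\big]e^{il\cdot y},$$
where $P_l$ is the projection orthogonal to $l$. Suppose that $j$ and $k$ are not parallel. Let $\mathbf n$ be a unit normal to their plane, and write $k^\perp=\mathbf n\times k$. Put $v=v_1j^\perp+v_2\mathbf n$ and $v'=v_1'k^\perp+v_2'\mathbf n$, with $v_2=v_2'=0$ if $D=2$. The projected vector is then
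$$(j^\perp\cdot k)\Big(v_1v_1'\,\frac{|k|^2-|j|^2}{|l|^2}\,l^\perp+(v_1v_2'-v_2v_1')\,\mathbf n\Big). \tag{4.7}$$

Call $k\to l$ a *step* if $k,l\in\mathcal Z$ and $j=l-k$ satisfies $|j|^2\le2$, $|j|\ne|k|$, and is not parallel to $k$. For a step and $v'\ne0$, formula (4.7) shows that the map $B(\cdot,v'e^{ik\cdot y}):F_j\to F_l$ is nonzero. It is onto if $v'\cdot j\ne0$.

The following moves within $\mathcal Z$ are steps:

- any unit move from a mode off the coordinate axes;
- any transverse unit move from a non-unit mode on an axis;
- the moves $e\to e'$ and $e\to2e+e'$, for orthogonal unit lattice vectors $e,e'$.

The first two types lead from any mode to a unit vector, and the third connects all unit vectors. From $e$ we reach $2e+e'$ and then $e+e'$. Further unit moves, with $e,e'$ suitably chosen, reach every mode off the axes and then every mode on them. Thus any two modes are joined by a sequence of steps.

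The field $B$ vanishes on each real space of modes $\pm k$. By the observation above, the modes $\pm l$ belong to $E_{n+1}$ whenever $k\to l$ is a step and the modes $\pm k$ belong to $E_n$. This proves (A3).

Now let $I\ne0$ be a complex invariant subspace. Order the modes by $\alpha\cdot k$, where $\alpha$ has rationally independent coordinates. The leading components of the elements of $I$ span a graded space $\bigoplus_kI_k$, with $I_k\subset F_k$, of the same dimension as $I$. This space is invariant, because $B(ve^{ij\cdot y},\cdot)$ shifts all modes by $j$.

Along a step, $I_k\ne0$ implies $I_l\ne0$, and $I_k=F_k$ implies $I_l=F_l$. So, for a unit vector $e$, the space $I_e$ contains some $v'e^{ie\cdot y}\ne0$. Choose a unit lattice vector $e'\perp e$ with $v'\cdot e'\ne0$. The step $e\to e'$ gives $I_{e'}=F_{e'}$, and then $I_k=F_k$ for all $k$. Hence $I$ is the whole space, which proves (A2). $\square$

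## Appendix A. Moment estimates

Fix a locally bounded noise path and put $z=\Sigma W^h_t$ and $y=X_t-z$. Then $\dot y=b(y+z)$. Since $y\cdot B(y+z)=-z\cdot B(y+z)$, we have $|y\cdot\dot y|\le C(1+|y|^2)$ on bounded time intervals. Solutions therefore exist for all positive and negative times.

It follows that $\Phi^t$ is a diffeomorphism of $\mathbb R^N$, smooth in $(x,u)$, with Jacobian $e^{-t\operatorname{tr}A}$. It depends continuously, in $C^\infty_{\rm loc}$, on $u$ and on the path in the uniform topology.

**Lemma A.1.** *Let $T>0$ and $\theta\in[\eta,4\eta]$. Let $P$ be a polynomial in the derivatives $\partial_{x,u}^\alpha\Phi^t(x)$, $|\alpha|\ge1$. Then, uniformly in $x$, $u$, $h$ and $t\le T$ (with $t\in h\mathbb N$ if $h>0$),*
$$\mathbb E\big[|P|\,e^{\theta|\Phi^t(x)|^2}\big]\le C\exp(\theta e^{-at}|x|^2).$$

**Proof:** Let $\vartheta\le8\eta$ and $\vartheta_s=\vartheta e^{-a(t-s)}$, and set
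$$Z_s=\vartheta_s|X_s|^2+a\int_0^s\vartheta_{s'}|X_{s'}|^2\,ds'-C_1s.$$
For $h=0$, Itô's formula and (3.1) show that $e^{Z_s}$ is a supermartingale if $C_1$ is large.

For $h>0$, between kicks we have $\dot Z_s\le-2a\vartheta_s|X_s|^2+\vartheta C_0-C_1$. Since $\mathbb Ee^{v\cdot\zeta_k}\le e^{|v|^2/2}$, the kick at time $kh$ multiplies the conditional expectation of $e^Z$ by at most $\exp(a\vartheta_{kh}h|X_{kh-}|^2+Ch)$. On the preceding interval, $|X_{kh-}|^2\le|X_s|^2+C_0h$ and $\vartheta_{kh}\le2\vartheta_s$. So the decrease between kicks compensates for the kick, and $e^{Z_{kh}}$ is a supermartingale. In both cases,
$$\mathbb E\exp\Big(\vartheta|X_t|^2+a\vartheta e^{-aT}\int_0^t|X_s|^2ds\Big)\le C\exp(\vartheta e^{-at}|x|^2). \tag{A.1}$$

Each derivative $\partial^\alpha_{x,u}X_t$ solves a linear integral equation with coefficient $Db(X_s)=O(1+|X_s|)$. The source consists of a derivative of $\Sigma$ applied to $W^h_t$, and the integral of a polynomial in lower derivatives with coefficients $O(1+|X_s|^2)$. By induction and Gronwall's inequality, for every $\epsilon>0$,
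$$|P|\le C_\epsilon\Big(1+\sup_{s\le T}|W_s^h|\Big)^{k}\exp\Big(\epsilon\int_0^t|X_s|^2ds\Big),$$
where $k$ depends only on $P$. The moments of $\sup|W^h|$ are bounded uniformly in $h$. We conclude by the Cauchy–Schwarz inequality and (A.1) with $\vartheta=2\theta$. $\square$

Taking $P=1$ and $\theta=\eta$, and then iterating, we get
$$\mathbb EV(\Phi^1x)\le\tfrac12V(x)+C,\qquad\sup_{t\ge0}\mathbb EV(\Phi^tx)\le CV(x). \tag{A.2}$$

## Appendix B. Brackets and controllability

Let $\mathfrak g$ be the Lie algebra generated by the matrices $B(v,\cdot)$. Its role in the hypoellipticity of the projective process was identified in [BBP22], and it was computed for large two-dimensional truncations in [BP21]. We only need its transitivity, which we derive from the following classical result.

**Theorem** (Cartan, Kobayashi–Nagano; see [FH12, Thm. 1.1]). *Let $\mathfrak h\subset\mathfrak{gl}(\mathbb C^N)$ be an irreducible complex Lie algebra. Suppose there is a nonzero symmetric bilinear map $B$ with $B(v,\cdot)\in\mathfrak h$ for all $v$. Then $\mathfrak h=\mathfrak{sl}(\mathbb C^N)$, or $\mathfrak h=\mathfrak{sp}(\mathbb C^N)$ for some symplectic form, or $\mathfrak h$ contains the identity.*

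The last alternative groups together $\mathfrak{gl}$, $\mathfrak{csp}$ and the isotropy algebras of the irreducible Hermitian symmetric spaces.

**Lemma B.1.** *For every $v\ne0$, $\mathfrak gv=\mathfrak g^Tv=\mathbb R^N$. Consequently, the connected group $G$ with Lie algebra $\mathfrak g$ is transitive on $\mathbb R^N\setminus\{0\}$.*

**Proof:** By (A2), $\mathfrak g$ is irreducible over $\mathbb R$. Suppose that its complexification is reducible. Then $\mathfrak g$ commutes with a complex structure on $\mathbb R^N$, and $B$, being symmetric, is complex bilinear. The flow of $B$ then consists of entire maps preserving $|x|$. These are linear by Liouville's theorem, so $B=0$, contrary to (A2).

The theorem above therefore applies to $\mathfrak g\otimes\mathbb C$. Its elements are traceless because $\operatorname{div}B=0$, so it equals $\mathfrak{sl}$ or $\mathfrak{sp}$. Both algebras, and their transposes, map each nonzero vector onto $\mathbb C^N$. Taking real parts gives the first claim. The orbits of $G$ in the connected set $\mathbb R^N\setminus\{0\}$ are thus open, which gives the second. $\square$

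**Lemma B.2.** *Let $Y=b$ or $Y=B$. Let $\mathfrak L$ be the smallest Lie algebra of vector fields that contains the $\sigma_j$ and is stable under brackets with $Y$. Then the lifts of $\mathfrak L$ span every tangent space of $M$ and of $M_2$.*

**Proof:** If a constant field $v$ belongs to $\mathfrak L$, so does $[v,[v,Y]]$, which is a nonzero multiple of $B(v)$. By (A3), $\mathfrak L$ contains all constant fields. Up to a constant field, $[v,Y]$ is a nonzero multiple of the linear field $B(v,\cdot)$. Hence $\mathfrak L\supset\mathbb R^N\rtimes\mathfrak g$, and Lemma B.1 applies. $\square$

**Lemma B.3.** *For Brownian noise and every $t>0$, the time-$t$ two-point chain on $M_2$ is strong Feller. It is also irreducible: from any point, it reaches every nonempty open set with positive probability. The same holds for the one-point chain.*

**Proof:** Lemma B.2 is the parabolic Hörmander condition on $M_2$, and the process never leaves $M_2$. It therefore has smooth transition densities and is strong Feller [IK74].

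For irreducibility we use the saturation method [Ju97, AS05]. For $t\ge0$, let $\mathcal S_t$ be the set of continuous maps $F$ of $\mathbb R^N$ with the following property. For all $x,y$ and $\epsilon>0$, some continuous noise path steers $(x,y)$ to within $\epsilon$ of $(Fx,Fy)$ in time less than $t+\epsilon$.

We have $\mathcal S_t\circ\mathcal S_{t'}\subset\mathcal S_{t+t'}$ and $e^{tb}\in\mathcal S_t$. If $F_n\in\mathcal S_{t_n}$ converges pointwise to a continuous map $F$ and $t_n\to t$, then $F\in\mathcal S_t$. Finally, $\mathcal S_0$ contains the translations $T_v$ with $v\in E_0$.

Suppose that $\mathcal S_0$ contains the translations by $E_n$, and let $v\in E_n$. As $\lambda\to\infty$, the field $\lambda^{-2}b(\cdot+\lambda v)$ converges locally uniformly to the constant $RB(v)$. Hence
$$T_{-\lambda v}\,e^{\lambda^{-2}b}\,T_{\lambda v}\longrightarrow T_{RB(v)}\in\mathcal S_0.$$
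Rescaling $v$ and composing, we obtain the translations by $E_{n+1}$. By (A3), all translations belong to $\mathcal S_0$.

For any $v$, the field $b_\lambda=b(\cdot+\lambda v)-b(\lambda v)$ is complete, and Trotter's formula gives $e^{tb_\lambda}\in\mathcal S_t$. Since $\lambda^{-1}b_\lambda\to2RB(v,\cdot)$, taking $t=1/\lambda$ shows that $\exp(2RB(v,\cdot))\in\mathcal S_0$. Thus $\mathcal S_0\supset\mathbb R^N\rtimes G$, and this group is transitive on $M_2$ by Lemma B.1.

Now let $O\subset M_2$ be open and nonempty, and choose a pair that $e^{tb}$ sends into $O$. We steer the initial pair close to it in a very short time, and use zero noise for the rest of $[0,t]$. The endpoint lies in $O$. The same is true for all nearby paths, and these have positive Wiener measure. The one-point statements follow by projection. $\square$
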